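# Expansion of a Coulomb plasma into vacuum: global solutions of the Vlasov–Poisson–Landau system and nonlinear stability of traveling Maxwellians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global classical solutions of finite mass for the Vlasov–Poisson–Landau system on $\mathbb R^3$ with Coulomb collisions. The data are small multiples of an open dense set of profiles. They need not be analytic or close to local equilibrium. Each solution converges to a local Maxwellian along logarithmically corrected rays. We also prove the nonlinear stability of traveling Maxwellians of arbitrary mass for the Landau–Coulomb equation. The main tool is a time-dependent symmetrizer built on the time–velocity weighted method of Xiao, Xiong and Zhao.

## 1. Introduction

We study, for $x,v\in\mathbb R^3$ and a fixed $\sigma\in\mathbb R$,
$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=Q(f,f),\qquad E=-\nabla\Phi,\qquad \Phi=\frac{\sigma}{4\pi|x|}*\int f\,dv. \tag{1.1}
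$$
The case $\sigma>0$ is a one-species plasma, $\sigma<0$ is a self-gravitating gas, and $\sigma=0$ is the Landau equation. The Coulomb collision operator acts in velocity:
$$
Q(g,h)=\nabla\cdot(A[g]\nabla h-B[g]h)=A[g]:\nabla^2h+8\pi gh,
$$
$$
A[g]=a*g,\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad B[g]=-\frac{2z}{|z|^3}*g .
$$
It commutes with translations and dilations of the velocity. Dispersion therefore does not weaken it, and it cannot be treated as a perturbation of free transport, however small the data.

### Previous results

*With a field.* Global classical solutions are known near a spatially constant Maxwellian, on the torus [G3] and on $\mathbb R^3$ [SZ, DYZ2], where the mass is infinite. Near vacuum there are results for cutoff Boltzmann collisions that dispersion makes perturbative, beginning with [G1]. Cao, Deng and Li [CDL] list the near-vacuum Vlasov–Poisson–Landau problem as open even for moderately soft potentials. I know of no global classical existence theorem for (1.1) with $\sigma\ne0$ and finite mass.

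*Without a field, near vacuum.* For kernels homogeneous of degree $\gamma+2$, Luk [Lu] treated $-2<\gamma<0$ and Chaturvedi [Ch] treated hard potentials. Recently X. Li [Li] proved global existence and thermalization for $-3\le\gamma\le-2$, which includes the Coulomb case $\gamma=-3$. His data are real-analytic in $v$, have polynomial velocity tails, and are perturbed Gaussians in $x$. Analyticity compensates for a derivative loss in his energy estimate, which does not close in finite regularity.

*Traveling Maxwellians.* Their stability is known for Boltzmann kernels with $\gamma>-2$; see [BGGL, HL]. For the Landau–Coulomb equation, Chaturvedi and Luk [CL] proved linear stability and left open whether nonlinear stability holds.

### New results

Fix $q>0$ and
$$
\rho(v)=\langle v\rangle^{-p}e^{-\mu|v|^2},\qquad p,\mu\ge0,\qquad p\ge7\ \text{ if }\mu=0 .
$$
Put $y=tv-x$ and write
$$
f(t,x,v)=\epsilon\,\rho(v)\,e^{-q|y|^2}u(t,y,v),\qquad 0<\epsilon\le1. \tag{1.2}
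$$
Let $\mathcal A_K$ be the set of nonnegative $u\in C_b^\infty(\mathbb R^6)$ such that
$$
\|u\|_{C^8}\le K,\qquad \int e^{-q|y|^2}u(y,v)\,dy\ge K^{-1}\quad\text{for all }v .
$$
Only eight derivatives enter the constants below. In the $C^8$ topology, $\bigcup_K\mathcal A_K$ is open and dense in the nonnegative cone of $C_b^\infty$.

We say that a global smooth nonnegative solution **thermalizes** if $\|\int f\,dv\|_\infty=O(t^{-3})$, $\|E\|_\infty=O(t^{-2})$, and
$$
f\Big(t,\ tX,\ X+\frac{w+\mathcal E_\infty(X)\log t}{t}\Big)\longrightarrow\mathcal M_\infty(X,w)\quad\text{in }L^1\cap L^\infty(\mathbb R^6). \tag{1.3}
$$
Here $\mathcal M_\infty(X,\cdot)$ is, for every $X$, a Maxwellian with positive density and temperature, and $\mathcal E_\infty$ is the field generated by $\int\mathcal M_\infty\,dw$. Uniqueness below refers to the class in Lemma 2.1.

**Theorem 1 (near vacuum).** For every $K$ there is $\epsilon_0>0$ such that, if $u(0)\in\mathcal A_K$ and $\epsilon\le\epsilon_0$, then (1.1) has a unique global solution, and it thermalizes. Moreover,
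$$
\sup_X\Big|\int(1,w,|w|^2)\Big(\frac{\mathcal M_\infty(X,w)}{\epsilon\rho(X)}-e^{-q|w|^2}u(0,w,X)\Big)dw\Big|\to0\quad\text{as }\epsilon\to0. \tag{1.4}
$$

For example, this covers $f_0=\epsilon\,n(x)e^{-|v|^2}$ for every nonzero $0\le n\in C_c^\infty$.

**Theorem 2 (traveling Maxwellians).** Let $\sigma=0$ and $\mathcal M=m_0e^{-\mu|v|^2-q|x-tv|^2}$, with arbitrary $m_0,\mu,q>0$. Let $f_0=(1+h_0)\mathcal M(0)$, where $h_0\in C_b^\infty$ and $\|h_0\|_{C^8}$ is sufficiently small. Then the solution is global and thermalizes, and
$$
\sup_{t\ge0}\|f-\mathcal M\|_{L^1}\le C\|h_0\|_\infty,\qquad \sup_{t\ge0}\|f-\mathcal M\|_{C^2_{y,v}}\le C\|h_0\|_\infty^{1/5}.
$$

Both follow from a result with no smallness assumption on the mass.

**Theorem 3 (outgoing data).** For every $K$ there is $t^*$ such that, if $t_1\ge t^*$, $0<\epsilon\le1$ and $u(t_1)\in\mathcal A_K$, then the solution exists on $[t_1,\infty)$ and thermalizes.

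The threshold $\epsilon_0$ depends on the lower bound in $\mathcal A_K$, so Theorem 1 does not cover a full ball around zero. Unlike [Li], we treat only Coulomb collisions and do not seek sharp rates.

### Method

In the variables $(X,w)$, equation (1.1) is a family of homogeneous Landau equations coupled by a weak transport term. This picture, and the comparison with the homogeneous flow on cells in $X$, appear in [Li]. The logarithmic shift is familiar from the Vlasov–Poisson system [IPWW].

We need one norm adapted both to transport and to collisions linearized at the local Maxwellian $M$. The weight $1/M$ suits the collisions, but transport costs it a factor $|w|^3$, and the solution need not have finite norm.

Xiao, Xiong and Zhao [XXZ], building on [DYZ1], use a Gaussian weight that decreases in time and so produces extra dissipation at large velocities. Their key step is to interpolate this with the degenerate collisional dissipation. That pays for polynomial time weights depending on the number of derivatives. (Decreasing Gaussian weights also appear in [CL, Li].) We use the same interpolation to pay for a polynomial time factor *inside the symmetrizer* $1/N$, where
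$$
N=M+s^{-2}\exp\big(-\beta_0(1+s^{-1/2})|w|^2\big)
$$
and $s$ is a local time. The weight is a multiplier, so transport loses no derivative. Its defect as a symmetrizer of the collisions is $O(s^{-2})$, which is integrable. The factor $|w|^3$ costs only logarithms.

Pairing a local Maxwellian with a wider Gaussian goes back to Caflisch [Ca]. The decomposition around the local Maxwellian is that of [LYY].

Throughout, constants may depend on $\sigma,p,\mu,q$. From Section 3 on they may also depend on $K$.

## 2. Local theory and a crude bound

In this section $C^k$ norms are taken in $(y,v)$, and $\|f\|_{(k)}=\|\langle y\rangle^6\langle v\rangle^6f\|_{C^k}$.

Consider the linear equation
$$
\partial_th=\mathsf A:\nabla^2h+\mathsf B\cdot\nabla h+\mathsf Ch+\mathsf S,\qquad \mathsf A\ge0. \tag{2.1}
$$
Suppose the coefficients, source and datum have bounded spatial derivatives of all orders, continuous in time. By Oleinik's theory [O; SV, §3.2], there is a unique solution of the same kind, and the maximum principle holds. If $\kappa_k(t)$ bounds the $C^k$ norms of the coefficients, then for $k\ge2$,
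$$
\|h(t)\|_{C^k}\le C_k\|h(t')\|_{C^k}+C_k\int_{t'}^t\big(\kappa_2\|h\|_{C^k}+\kappa_k\|h\|_{C^2}+\|\mathsf S\|_{C^k}\big). \tag{2.2}
$$
To see this, apply the maximum principle to $\sum_{|\alpha|\le k}|\partial^\alpha h|^2$. Terms with exactly one derivative on $\mathsf A$ are absorbed by $2\sum\mathsf A\nabla\partial^\alpha h\cdot\nabla\partial^\alpha h$, using Oleinik's inequality $|\partial\mathsf A:H|^2\le C\kappa_2\operatorname{tr}(H\mathsf AH)$ for symmetric $H$. The other products are bounded by interpolation between $C^2$ and $C^k$.

**Lemma 2.1.** Let $t_1\ge0$ and $0\le u(t_1)\in C_b^\infty$.

1. Equation (1.1) has a unique maximal nonnegative classical solution with $\|f\|_{(2)}$ locally bounded. It continues as long as this norm stays bounded, and $u\in C_b^\infty$ locally uniformly in time.
2. Let $c(t)=2\mu+2qt^2$. Both $\langle y\rangle^6\langle v\rangle^6f$ and $e^{c\Phi}u$ solve equations (2.1) with $\mathsf S=0$. The coefficients are linear in $f$, and $\kappa_k\le C_k\|f\|_{(k)}$ uniformly in time.
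3. If $t_1\ge1$, $\|u(t_1)\|_{C^8}\le K$ and $\|f(t)\|_{(2)}\le\Lambda t^{1/4}$ on $[t_1,t_2]$, then $\|u(t)\|_{C^8}\le\exp(C_{K,\Lambda}t^{5/4})$ there.

*Proof.* For each $t$, the variables $x'=x/\langle t\rangle$ and $v'=(v+ty)/\langle t\rangle$ are orthonormal coordinates on $\mathbb R^6_{y,v}$. By dilation invariance, $Q$ is the same operator acting in $v'$. Its coefficients are bounded in $C^k$ by $C_k\|f\|_{(k)}$. So are
$$
\langle t\rangle\Phi,\qquad \langle t\rangle^2E,\qquad \langle t\rangle\,x\cdot E,\qquad \langle t\rangle^2\partial_t\Phi. \tag{2.3}
$$
Indeed, $\int\langle(y,v)\rangle|\partial^\alpha f|\,dv'$ is bounded in $L^1\cap L^\infty(dx')$, and $\partial_t\Phi$ is expressed through the current by the continuity equation. This proves (2) for the polynomial weight, whose logarithm has bounded derivatives.

For the Gaussian weight put $\Psi=\mu|v|^2+q|y|^2$. Its Hessian in $v'$ is a bounded multiple of $I$. Since $a(z)z=0$,
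$$
A[f]\nabla_{v'}\Psi=a*(f\nabla_{v'}\Psi),
$$
and similarly for $A[f]\nabla_{v'}\Psi\cdot\nabla_{v'}\Psi$. So these terms obey the same bounds. The transport part gives
$$
(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)(\Psi+c\Phi)=4qt\,\Phi+c\,\partial_t\Phi-2qt\,x\cdot E,
$$
which is controlled by (2.3). (This combines Guo's potential weight [G3] with the pseudo-conformal identity [IR].) The factor $\langle v\rangle^p$ is treated as before. This proves (2).

For existence, iterate the linear equation in which the field and the first argument of $Q$ come from the previous iterate, using the polynomial weight. The iterates are nonnegative. By (2.2), they are bounded in $\|\cdot\|_{(2)}$ for a time depending only on that norm of the datum. They are bounded in all higher norms on the same interval, since (2.2) is linear in the higher norms.

The difference of two iterates solves (2.1) with a source bounded by $C$ times the $\|\cdot\|_{(0)}$ norm of the previous difference. The maximum principle gives convergence, and likewise uniqueness. Solving the linear equation for $e^{c\Phi}u$ and using linear uniqueness gives $u\in C_b^\infty$.

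For (3), estimate (2.2) first gives $\|f\|_{(8)}\le\exp(Ct^{5/4})$. Since $\|c\Phi\|_\infty\le Ct^{5/4}$, the same bound holds for $\|e^{\pm c\Phi}\|_{C^8}$. Now apply (2.2) to $e^{c\Phi}u$, first with $k=2$ and then with $k=8$. ∎

## 3. Collision estimates

The velocity variable is now $w$. For a vector $\xi$ and a weight $m>0$, define
$$
|\xi|_w^2=\langle w\rangle^{-3}(|\xi|^2+|w\times\xi|^2),\qquad |g|_*=\|\langle w\rangle^5g\|_{L^2},
$$
$$
\|h\|_m^2=\int mh^2\,dw,\qquad [h]_m^2=\int m\big(|\nabla h|_w^2+\langle w\rangle^{-1}h^2\big)dw .
$$
Call a weight $N$ *regular* if $|\nabla\log N|_w\le C\langle w\rangle^{-1/2}$. Maxwellians with parameters in a compact set are uniformly regular, and so are their positive linear combinations. For regular $N$,
$$
[N\phi]_{1/N}\simeq[\phi]_N,\qquad \|\langle w\rangle^{-3/2}N^{-1/2}h\|_{H^1}\le C[h]_{1/N}. \tag{3.1}
$$

**Lemma 3.1.** We have $A[|g|]\xi\cdot\xi\le C|g|_*|\xi|_w^2$. For regular $N$,
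$$
\Big|\int Q(g,h)\phi\Big|\le C|g|_*[h]_{1/N}[\phi]_N. \tag{3.2}
$$
If $G\ge0$, $\int G\ge c_0$ and $|G|_*\le C_0$, then $A[G]\xi\cdot\xi\ge c|\xi|_w^2$, with $c=c(c_0,C_0)>0$.

*Proof.* We have $a(z)\xi\cdot\xi=|z\times\xi|^2/|z|^3$. If $|w-w_*|\le\langle w\rangle/2$, then $\langle w_*\rangle\ge\langle w\rangle/2$. Treating this region and its complement separately gives
$$
a(w-w_*)\xi\cdot\xi\le C\langle w_*\rangle^3(1+|w-w_*|^{-1})|\xi|_w^2 .
$$
This proves the first claim, which bounds the $A$ part of (3.2). The same splitting gives
$$
|B[g]|\le C|g|_*\langle w\rangle^{-2}+C\langle w\rangle^{-3}J,\qquad J=|z|^{-2}*(\langle\cdot\rangle^3|g|).
$$
By the Hardy–Littlewood–Sobolev inequality, $\|J\|_{L^3}\le C\|\langle w\rangle^3g\|_{L^{3/2}}\le C|g|_*$. Cauchy–Schwarz, Hölder's inequality with exponents $(3,6,2)$, and (3.1) then bound $\int hB[g]\cdot\nabla\phi$.

For the lower bound, take a fixed ball $\mathcal B$ on which $G$ has mass at least $c_0/2$. Then
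$$
A[G]\xi\cdot\xi\ge c\langle w\rangle^{-3}\int_{\mathcal B}G(w_*)|w\times\xi-w_*\times\xi|^2dw_* .
$$
The form $\int_{\mathcal B}G|\xi'-w_*\times\xi|^2dw_*$ is positive definite in $(\xi,\xi')$. It is uniformly so in $G$, by weak compactness in $L^2(\mathcal B)$. ∎

For $\omega=e^{-\beta|w|^2}$, integration by parts gives
$$
\int Q(G,\omega\phi)\phi=-\int\omega A[G]\nabla\phi\cdot\nabla\phi+\int\omega\phi^2\big(2\beta^2A[G]w\cdot w-\beta\operatorname{tr}A[G]+4\pi G\big). \tag{3.3}
$$
By (3.1) and interpolation,
$$
\int G\omega\phi^2\le|G|_*\|\langle w\rangle^{-3/2}\omega^{1/2}\phi\|_{L^4}^2\le C|G|_*[\phi]_\omega^{3/2}\|\phi\|_\omega^{1/2}.
$$
Hence, for $G$ as in the last part of Lemma 3.1,
$$
\int Q(G,h)\,h/\omega\le-c[h]_{1/\omega}^2+C\|h\|_{1/\omega}^2. \tag{3.4}
$$

### The symmetrizer

Let
$$
\mathcal G_K=\{e^{-q|w|^2}u(w,v_0):u\in\mathcal A_K,\ v_0\in\mathbb R^3\}.
$$
The *moments* of $G$ are $U=\int(1,w,|w|^2)G\,dw$, and $M_U$ is the Maxwellian with these moments. The moments of $\mathcal G_K$ have a compact neighbourhood $\mathcal U$ on which density and temperature are positive. Fix $0<\beta_0\le q/400$ so small that, for $M=M_U$ with $U\in\mathcal U$,
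$$
M\le Ce^{-8\beta_0|w|^2},\qquad 8\beta_0\int|w|^2M\le\int M. \tag{3.5}
$$

Let $L_Mh=Q(M,h)+Q(h,M)$. Let $\Pi$ be the orthogonal projection of $L^2(M\,dw)$ onto $\mathcal I=\operatorname{span}\{1,w,|w|^2\}$, and put $\phi^\perp=\phi-\Pi\phi$. We use the classical coercivity estimate [G2]
$$
\int L_M(M\phi)\,\phi\le-c[\phi^\perp]_M^2. \tag{3.6}
$$
By translation and dilation it is uniform on $\mathcal U$. Also $L_M(M\psi)=0$ for $\psi\in\mathcal I$, and $Q(g,h)+Q(h,g)$ always has zero moments.

**Lemma 3.2.** Let $\beta\in[\beta_0,4\beta_0]$, $\omega=e^{-\beta|w|^2}$ and $N=M+\eta\omega$, with $\eta>0$ sufficiently small. Write $h=\tilde h+M\psi$, where $\tilde h$ has zero moments and $\psi\in\mathcal I$. With $\phi=h/N$,
$$
\int(L_Mh)\,\phi\le-c\Big([\phi^\perp]_N^2+[\tilde h]_{1/N}^2+\eta[\phi]_\omega^2\Big)+C\eta\,\|\langle w\rangle^{-1/2}h\|_{1/N}^2 .
$$
The constants are independent of $\eta$, $\beta$ and $U\in\mathcal U$.

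*Proof.* Since $a(z)z=0$,
$$
2\beta^2A[M]w\cdot w-\beta\operatorname{tr}A[M]\le2\beta\int\frac{\beta|w_*|^2-1}{|w-w_*|}M(w_*)\,dw_* .
$$
By (3.5), the right side is at most $-c/|w|$ for large $|w|$. On bounded sets $\omega\le CM$. So (3.3) and Lemma 3.1 give
$$
\int Q(M,\omega\phi)\phi\le-c[\phi]_\omega^2+C[\phi]_M^2 .
$$
By (3.2) with weight $M$, we have $|\int Q(\omega\phi,M)\phi|\le C[\phi]_\omega[\phi]_M$. Since $h=M\phi+\eta\omega\phi$, these bounds and (3.6) yield
$$
\int(L_Mh)\phi\le-c[\phi^\perp]_M^2-c\eta[\phi]_\omega^2+C\eta[\phi]_M^2 .
$$
Put $e=\|\langle w\rangle^{-1/2}h\|_{1/N}$. The coefficients of $\Pi\phi$ and $\psi$ are $O(e)$. Therefore
$$
[\phi]_M^2\le2[\phi^\perp]_M^2+Ce^2,\qquad[\phi^\perp]_\omega^2\le2[\phi]_\omega^2+Ce^2 .
$$
For small $\eta$ this proves the claim without the term $[\tilde h]_{1/N}^2$.

To recover that term, note that $M(\psi-\Pi\phi)$ has the same moments as $\eta\omega\phi$. So the coefficients of $\psi-\Pi\phi$ are $O(\eta^{1/2}e)$. Moreover,
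$$
\tilde h/N=\phi^\perp+(\Pi\phi-\psi)+\psi\,\eta\omega/N .
$$
We have $|\nabla(\eta\omega/N)|\le C\langle w\rangle\eta\omega/N$ and $N(\eta\omega/N)^2\le\eta\omega$. Hence $[\tilde h]_{1/N}^2\le C[\phi^\perp]_N^2+C\eta e^2$. ∎

### The homogeneous flow

We use two published results on $\partial_\tau\bar G=Q(\bar G,\bar G)$.

* **Guillen–Silvestre [GS].** A nonnegative datum bounded by a Maxwellian has a unique global classical solution. It is smooth and Schwartz for positive times, and its Fisher information $\int|\nabla\bar G|^2/\bar G$ is nonincreasing.
* **Carrapatoso–Desvillettes–He [CDH, Theorem 2(i)].** For normalized data with finite entropy and all moments finite, the entropy relative to the associated Maxwellian is at most $C_j(1+\tau)^{-j}$ for every $j$. The constant is controlled by $j$, the initial entropy and one initial moment.

**Lemma 3.3.** Let $\bar G(0)\in\mathcal G_K$ have moments $\bar U$, and put $\bar M=M_{\bar U}$ and $m=e^{3\beta_0|w|^2}$. Uniformly on $\mathcal G_K$,
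$$
\sup_\tau\|\bar G\|_m\le C,\qquad\int_0^T[\bar G]_m^2\,d\tau\le C_T,\qquad\lim_{\tau\to\infty}\|\bar G-\bar M\|_m=0 .
$$

*Proof.* The argument of Lemma 2.1, without $x$, together with [GS] shows that $e^{q|w|^2}\bar G\in C_b^\infty$ on bounded time intervals. A nonnegative function satisfies $|\nabla u|^2\le C\|\nabla^2u\|_\infty u$, so the initial Fisher information is at most $C$. Monotonicity and Sobolev's inequality give $\|\bar G\|_{L^3}\le C$ for all times.

For even $j\geq 2$, the symmetrized weak form of $Q$ then gives
$$
\frac d{d\tau}\int\langle w\rangle^j\bar G\le C_j\iint\frac{\langle w\rangle^{j-2}\bar G\bar G_*}{|w-w_*|}\le C_j\int\langle w\rangle^{j-2}\bar G .
$$
So all moments grow at most polynomially. Put $\bar g=\bar G-\bar M$. By [CDH] and Pinsker's inequality, $\|\bar g\|_{L^1}$ decays faster than any power. The normalization is uniform because $\mathcal U$ is compact. Interpolating,
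$$
|\bar g|_*\le\|\bar g\|_{L^3}^{3/4}\|\langle w\rangle^{20}\bar g\|_{L^1}^{1/4}\to0 ,
$$
and $|\bar G|_*\le C$ for all times.

Now (3.4) with $\beta=4\beta_0$ bounds $\|\bar G\|_{1/\omega}$ and $\int[\bar G]_{1/\omega}^2d\tau$ on bounded intervals. For a fixed small $\eta$ and $N=\bar M+\eta\omega$, Lemma 3.2 and (3.2) give
$$
\tfrac12\tfrac d{d\tau}\|\bar g\|_{1/N}^2\le(-c+C\eta+C|\bar g|_*)[\bar g]_{1/N}^2 .
$$
This is nonpositive for large $\tau$. Thus $\|\bar g\|_{1/\omega}$ is bounded for all times. Interpolation with $|\bar g|_*\to0$ finishes the proof. ∎

## 4. Stability of homogeneous solutions under weak transport

Let $Z\in\mathbb R^3$ and $D=(\nabla_Z,\delta\nabla_w)$. The operator $Q$ obeys the Leibniz rule for $D$. Let $r:[0,\tau_*]\to[1,2]$ be smooth and nonincreasing. Put $\Omega_\tau=\{|Z|<r(\tau)\}$, with outer normal $\mathbf n$, and write $\iint$ for integration over $\Omega_\tau\times\mathbb R^3$.

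Let $b=(b_Z,b_w)$ be affine in $w$, with $D\cdot b=0$, and put $\mathcal T=b\cdot D$. For any density $e$,
$$
\frac d{d\tau}\iint e=\iint(\partial_\tau+\mathcal T)e+\int_{\partial\Omega_\tau}\!\int(\dot r-b_Z\cdot\mathbf n)\,e. \tag{4.1}
$$

**Proposition 4.1.** There are $\zeta_*,C>0$, depending on $K$ but not on $\tau_*$, with the following property. Let $0<\delta\le\zeta\le\zeta_*$ and $\bar G_0\in\mathcal G_K$, with moments $\bar U$. Let $G$ be a smooth solution of
$$
(\partial_\tau+\mathcal T)G=Q(G,G)
$$
with every derivative $O(e^{-q|w|^2/3})$. Assume:

* **(H1)** The coefficients of $b$, as an affine function of $w$, have $H^8(\{|Z|<2\})$ norm at most $\zeta(1+\tau)^{-3/2}$.
* **(H2)** At $\tau=0$,
$$\iint e^{3\beta_0|w|^2}\Big(|G-\bar G_0|^2+\sum_{1\le|\alpha|\le8}|D^\alpha G|^2\Big)\le\zeta^2 .$$
* **(H3)** We have $\int_0^{\tau_*}(1+\tau)^3\mathcal F\,d\tau\le\zeta^2$, where
$$\mathcal F=\int_{\partial\Omega_\tau}\!\int(\dot r-b_Z\cdot\mathbf n)_+\,e^{3\beta_0|w|^2}\sum_{|\alpha|\le8}|D^\alpha G|^2 .$$

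Let $U(\tau,Z)$ be the moments of $G$. Then, for $\tau\le\tau_*$,
$$
\sum_{|\alpha|\le8}\iint e^{\beta_0|w|^2}|D^\alpha G|^2+(1+\tau)^{1/4}\iint|G-M_U|^2\le C, \tag{4.2}
$$
$$
|U-\bar U|+(1+\tau)^{3/2}|\partial_\tau U|\le C\zeta\quad\text{on }\Omega_\tau. \tag{4.3}
$$

*Proof.* Sums over $\alpha$ run over $|\alpha|\le8$. We repeatedly use $H^2(\Omega_\tau)\subset L^\infty$ for Hilbert-valued functions.

**Step 1: a bounded interval $[0,T]$.** Let $\bar G$ be the homogeneous solution with datum $\bar G_0$. Put $h_0=G-\bar G$, and $h_\alpha=D^\alpha G$ for $\alpha\ne0$. Then
$$
(\partial_\tau+1_{\alpha\ne0}\mathcal T)h_\alpha=Q(\bar G,h_\alpha)+Q(h_\alpha,\bar G)+\sum_{\alpha'\le\alpha}\binom\alpha{\alpha'}Q(h_{\alpha'},h_{\alpha-\alpha'})+S_\alpha ,
$$
where $S_0=-\mathcal TG$, and $S_\alpha=-[D^\alpha,\mathcal T]G$ for $\alpha\ne0$.

Take $\omega=\exp(-\beta_0(2+(1+\tau)^{-1/2})|w|^2)$ and set
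$$
Y=\sum\iint\frac{h_\alpha^2}\omega,\qquad\mathcal D=\sum\int_{\Omega_\tau}[h_\alpha]_{1/\omega}^2,\qquad\mathcal W=(1+\tau)^{-3/2}\sum\iint\langle w\rangle^2\frac{h_\alpha^2}\omega .
$$
In each product, put the coefficient ($h_{\alpha'}$ or $D^{\alpha'}b$) in $L_Z^\infty$ if $|\alpha'|\le6$. Otherwise put the other factor in $L_Z^\infty$.

By (3.2), the quadratic terms contribute at most $CY^{1/2}\mathcal D$. The sources contain only derivatives of $G$ of orders $1$ to $8$. Together with $\mathcal T\omega$, they contribute at most $C\zeta\mathcal W$. Using (3.2), (3.4) and (4.1), we obtain
$$
\dot Y+c\mathcal D+c\mathcal W\le C\big(1+[\bar G]_{1/\omega}^2\big)Y+CY^{1/2}\mathcal D+C\zeta\mathcal W+\mathcal F .
$$
For $\zeta$ small depending on $T$, Lemma 3.3 and a continuity argument give
$$
Y\le C_T\zeta^2\quad\text{on }[0,\min(T,\tau_*)]. \tag{4.4}
$$

**Step 2: unknowns for $\tau\ge T$.** We will choose, in this order, $s_0\ge3$ large, $\nu$ small, $T\ge s_0$ large, and $\zeta_*\le\nu$ small. In Steps 2 and 3, unmarked constants do not depend on these choices. Put
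$$
s=s_0+\tau-T,\qquad\ell=\log s,\qquad\lambda=\zeta s^{-3/2},\qquad\eta=s^{-2},
$$
$$
M=M_U,\qquad g=G-M,\qquad\omega=e^{-\beta_0(1+s^{-1/2})|w|^2},\qquad N=M+\eta\omega .
$$
Since $s\le1+\tau$, the coefficients of $b$ are bounded in $H^8$ by $\lambda$.

Every $D^\alpha g$ has zero moments. We now redefine
$$
h_\alpha=\begin{cases}D^\alpha g+\partial_UM\cdot\partial_Z^\alpha U&\text{if }D^\alpha\text{ consists of eight }Z\text{-derivatives},\\ D^\alpha g&\text{otherwise}.\end{cases}
$$
Put $R_\alpha=D^\alpha G-h_\alpha$ and $\phi_\alpha=h_\alpha/N$. The added term lies in $M\mathcal I$. It ensures that $R_\alpha$ contains derivatives of $U$ only up to order seven.

With $\vartheta_\alpha=s^{(8-|\alpha|)/32}$, define
$$
Y=\sum\vartheta_\alpha\iint\frac{h_\alpha^2}N,\qquad\mathcal W=s^{-3/2}\sum\vartheta_\alpha\iint\eta\omega|w|^2\phi_\alpha^2,
$$
$$
\mathcal D=\sum\vartheta_\alpha\int_{\Omega_\tau}\Big([\phi_\alpha^\perp]_N^2+[D^\alpha g]_{1/N}^2+\eta[\phi_\alpha]_\omega^2\Big).
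$$
Assume, for a continuity argument, that
$$
Y\le\nu^2,\qquad\|U-\bar U\|_{H^7(\Omega_\tau)}\le\nu. \tag{4.5}
$$
The eighth derivatives of $U$ are moments of the $h_\alpha$. So $\|U-\bar U\|_{H^8}\le C\nu$, and $U\in\mathcal U$. Also $\iint|D^\alpha g|^2/N\le C\nu^2$ and $\iint|D^\alpha G|^2/N\le C$. Taking moments of the equation gives
$$
\|\partial_\tau U\|_{H^7(\Omega_\tau)}\le C\lambda. \tag{4.6}
$$

By (3.5), $\langle w\rangle^jM\le C_j\eta\omega$ when $|w|^2\ge C\ell$. Hence
$$
\langle w\rangle^jM\le C_j\ell^{j/2}N,\qquad\langle w\rangle^2N\le C\ell N+\eta\omega|w|^2. \tag{4.7}
$$
In particular $|\nabla_Z^jN|\le C\ell^jN$ for $j\le2$. Sobolev's inequality therefore gives
$$
\sup_Z\|h\|_{1/N}^2\le C\ell^4\sum_{j\le2}\int_{\Omega_\tau}\|\nabla_Z^jh\|_{1/N}^2, \tag{4.8}
$$
and the same bound with $[\cdot]_{1/N}$ in place of $\|\cdot\|_{1/N}$.

Since $Q(M,M)=0$, the equation for $h_\alpha$ is
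$$
(\partial_\tau+\mathcal T)h_\alpha=L_Mh_\alpha+\Gamma_\alpha+S_\alpha,
$$
where
$$
\Gamma_\alpha=\sum_{0\ne\alpha'\le\alpha}\binom\alpha{\alpha'}\Big(Q(D^{\alpha'}M,D^{\alpha-\alpha'}g)+Q(D^{\alpha-\alpha'}g,D^{\alpha'}M)\Big)+D^\alpha Q(g,g),
$$
$$
S_\alpha=-[D^\alpha,\mathcal T]G-(\partial_\tau+\mathcal T)R_\alpha .
$$

**Step 3: the energy inequality.** We compute $\dot Y$ by (4.1) and estimate each contribution.

*(a) Linear collisions.* By Lemma 3.2, these contribute at most $-c\mathcal D+Cs^{-2}Y$.

*(b) The terms $\Gamma_\alpha$.* They have zero moments, so they may be tested against $\phi_\alpha^\perp$. Put
$$
k_{\alpha'}=1_{\alpha'\ne0}[D^{\alpha'}M]_{1/N}+|D^{\alpha'}g|_* .
$$
Then $\|k_{\alpha'}\|_{L_Z^2}\le C\nu$, and $\|k_{\alpha'}\|_{L_Z^\infty}\le C\nu$ for $|\alpha'|\le6$. Here we used $\delta\le\nu$. By (3.2) and $|h|_*\le C[h]_{1/N}$,
$$
\Big|\int\Gamma_\alpha\phi_\alpha\,dw\Big|\le C\sum_{\alpha'\le\alpha}k_{\alpha'}[D^{\alpha-\alpha'}g]_{1/N}[\phi_\alpha^\perp]_N .
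$$
For $|\alpha'|\le6$, use the $L_Z^\infty$ bound and $\vartheta_\alpha\le\vartheta_{\alpha-\alpha'}$. For $|\alpha'|\ge7$ we have $|\alpha-\alpha'|+2\le|\alpha|-5$. The time weights then absorb the logarithm in (4.8):
$$
\vartheta_\alpha\sup_Z[D^{\alpha-\alpha'}g]_{1/N}^2\le C\ell^4s^{-5/32}\mathcal D\le C\mathcal D .
$$
The total contribution is at most $C\nu\mathcal D$.

*(c) The sources.* We claim that
$$
\iint\langle w\rangle^{-2}S_\alpha^2/N\le C\lambda^2\ell^4 .
$$
For the commutator, argue as in Step 1 and use (4.8).

The function $(\partial_\tau+\mathcal T)R_\alpha$ is $M$ times a polynomial in $w$. Each term contains either a coefficient of $b$, or a derivative of $\partial_\tau U$ of order at most seven. The remaining factors are smooth functions of $U$ and derivatives of $U$ of order at most eight. There are at most nine $Z$-derivatives in total, so all factors but one lie in $L_Z^\infty$. By (4.6), the coefficients of the polynomial are $O(\lambda)$ in $L_Z^2$. Since $N\ge M$, the claim follows.

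By (4.7) and $\vartheta_\alpha\le s^{1/4}$, the sources contribute at most
$$
C\lambda\ell^2s^{1/8}\big(\ell Y+s^{3/2}\mathcal W\big)^{1/2}\le C\zeta\mathcal W+C\zeta\ell^4s^{-5/4}.
$$

*(d) The weights.* We have $|(\partial_\tau+\mathcal T)M|\le C\lambda\langle w\rangle^3M$ and $|\mathcal T\omega|\le C\lambda\langle w\rangle^2\omega$. By (4.7),
$$
-(\partial_\tau+\mathcal T)N\le C\lambda\ell^{3/2}N+\eta\omega\Big(\frac2s-\Big(\frac{\beta_0}2-C\zeta\Big)s^{-3/2}|w|^2\Big).
$$
This produces the good term $-c\mathcal W$ and an error $C\lambda\ell^{3/2}Y$. Two terms with nonintegrable coefficients remain:
$$
\frac2s\sum\vartheta_\alpha\iint\eta\omega\phi_\alpha^2\qquad\text{and}\qquad\sum_{|\alpha|\le7}\dot\vartheta_\alpha\iint\frac{|D^\alpha g|^2}N,\quad\text{with }\dot\vartheta_\alpha\le\frac{\vartheta_\alpha}s .
$$
Here we use the interpolation of [XXZ, Lemma 2.4], in the elementary form
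$$
\frac1s\le2s^{-1/2}\Big(\langle w\rangle^{-1}+s^{-3/2}|w|^2\,1_{\langle w\rangle\ge\sqrt s}\Big).
$$
On $\langle w\rangle\ge\sqrt s$ we have $N\le C\eta\omega$. Both terms are therefore bounded by $Cs^{-1/2}(\mathcal D+\mathcal W)$.

*(e) The boundary.* Use $h_\alpha^2\le2|D^\alpha G|^2+2R_\alpha^2$. The first part contributes at most $Cs^{9/4}\mathcal F$. For the second, $(\dot r-b_Z\cdot\mathbf n)_+\le C\lambda\langle w\rangle$. The coefficients of the polynomial $R_\alpha/M$ are bounded in $H^1(\Omega_\tau)$, hence in $L^2(\partial\Omega_\tau)$. So this part contributes at most $C\lambda s^{1/4}$.

For $s_0$ large and $\nu$ small, (a)–(e) give
$$
\dot Y\le Cs^{-2}Y+C\zeta\ell^4s^{-5/4}+C(1+\tau)^3\mathcal F .
$$
Hence $Y(\tau)\le C(Y(T)+\zeta)$.

**Step 4: conclusion.** By (4.4), $\|U(T)-\bar U\|_{H^8}\le C_T\zeta$. Write $g=(G-\bar G)+(\bar G-\bar M)+(\bar M-M)$. For $\alpha\ne0$, both $D^\alpha G$ and $R_\alpha$ are $O(C_T\zeta)$ at time $T$, in $L^2$ with weight $e^{2\beta_0|w|^2}$. Therefore
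$$
Y(T)\le C_{s_0}\Big(\|\bar G(T)-\bar M\|_{e^{3\beta_0|w|^2}}^2+C_T\zeta^2\Big).
$$
By (4.6), $\|U(\tau)-\bar U\|_{H^7}\le C_T\zeta$. Choose $T$ large by Lemma 3.3, and then $\zeta_*$ small. Both bounds in (4.5) then hold with $\nu/2$ in place of $\nu$, so they persist up to $\tau_*$.

Since $N\le Ce^{-\beta_0|w|^2}$ and $\vartheta_0=s^{1/4}$, this and (4.4) give (4.2). Taking moments of the equation and using (H1), (H2) and (4.2) gives (4.3). ∎

## 5. Proof of Theorem 3

For $t\ge t_1$ define
$$
X=\frac xt,\qquad\mathcal E(t,X)=t^2E(t,tX),\qquad P(t,X)=\int_{t_1}^t\mathcal E(t',X)\frac{dt'}{t'},\qquad w=y-P(t,X),
$$
and let $F(t,X,w)=f(t,x,v)$. Then $\mathcal E$ is the field generated by $n=\int F\,dw$, and
$$
\partial_tF+t^{-2}\,\mathsf b\cdot\nabla_{X,w}F=Q(F,F),\qquad\mathsf b=\big(w+P,\ -((w+P)\cdot\nabla_X)P\big). \tag{5.1}
$$
The field $\mathsf b$ is divergence free and affine in $w$.

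For every $\theta\in(0,1)$,
$$
\rho(X+z)\le C_\theta\,\rho(X)^{1-\theta}e^{C_\theta|z|^2},\qquad|\nabla\log\rho|\le C_\theta\min(\langle X\rangle,\rho^{-\theta}), \tag{5.2}
$$
and $\nabla^2\log\rho$ is bounded. From now on $\theta=10^{-3}$.

Fix $\zeta\le\zeta_*$. We will choose $\delta_0\le\zeta$ small, then $\Lambda$ large, then $t_1$ large. Constants $C$ do not depend on these parameters or on $\epsilon$. Constants $C_\Lambda$ may depend on $\Lambda$.

The bootstrap assumption on an interval $[t_1,t_2]$ is
$$
\|\langle w\rangle^{12}F(t)\|_{H^8(B_1(X_0)\times\mathbb R^3)}\le\Lambda\,\epsilon\,\rho(X_0)^{0.95}\quad\text{for all }X_0. \tag{B}
$$
By Lemma 2.1 and (5.2), it holds at $t_1$ with a constant $C$, and the best constant is continuous in time. By Sobolev's inequality, (B) also bounds four derivatives of $F$ pointwise.

### Step 1: the field, and the inflow into shrinking balls

By (B), $\|n\|_{H^8(B_1(X_0))}\le C_\Lambda\langle X_0\rangle^{-6}$. Hence $|\mathcal E|\le C_\Lambda\langle X\rangle^{-2}$. Interior elliptic regularity gives
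$$
\|P(t)\|_{H^9(B_3(X_0))}\le C_\Lambda\langle X_0\rangle^{-2}\log t. \tag{5.3}
$$
So the coefficients of $\mathsf b$ are bounded in $H^8(B_3(X_0))$ by $C_\Lambda\log^2t$.

Since $X=v-y/t$ and $w=y-P$, (B) and (5.3) bound $\|f\|_{(2)}$ by $C_\Lambda$ times a power of $\log t$. Lemma 2.1(3) therefore applies. It bounds $u$, and hence also $P$, in $C^8$ by $\exp(C_\Lambda t^{5/4})$. Using (5.2), we get for $|\alpha|\le8$ and $|X-X_0|\le3$,
$$
|\partial^\alpha F(t,X,w)|\le\epsilon\rho(X_0)^{1-\theta}e^{-q|w|^2/3}\exp(C_\Lambda t^{5/4}). \tag{5.4}
$$
At $t=t_1$ the last factor can be replaced by $C$.

Consider a ball $|X-X_0|<R+t^{-1/4}$ with $0<R\le2$. The inflow density on its boundary is
$$
j=\big(-\tfrac14t^{-5/4}-t^{-2}(w+P)\cdot\mathbf n\big)_+\le\langle w\rangle\,1_{|w|\ge t^{3/4}/5}.
$$
On the support of $j$, the Gaussian in (5.4) supplies a factor $e^{-ct^{3/2}}$. This beats $\exp(C_\Lambda t^{5/4})$. So for large $t_1$,
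$$
\int_{|X-X_0|=R+t^{-1/4}}\int j\,e^{q|w|^2/2}\sum_{|\alpha|\le8}|\partial^\alpha F|^2\le\epsilon^2\rho(X_0)^{2-2\theta}e^{-t}. \tag{5.5}
$$

### Step 2: before collisions matter near $X_0$

Fix $X_0$ and put
$$
\rho_0=\epsilon\rho(X_0),\qquad t_0=t_0(X_0)=\max(t_1,\rho_0^{-3/4}).
$$
We claim that, for $t_1\le t\le\min(t_0,t_2)$,
$$
\sum_{|\alpha|\le8}\int_{B_2(X_0)}\int e^{q|w|^2/4}|\partial^\alpha F|^2\le C\epsilon^2\rho(X_0)^{2-2\theta}. \tag{5.6}
$$

Let $\omega=\exp(-\frac q4(1+t^{-1/2})|w|^2)$ and $\phi_\alpha=\partial^\alpha F/\omega$. Let $Y=\sum\iint\omega\phi_\alpha^2$, integrated over $|X-X_0|<2+t^{-1/4}$. By (B) and (5.2), the $H^8$ norm of $\langle w\rangle^{12}F$ over $B_4(X_0)$ is at most $\kappa=C_\Lambda\rho_0^{0.9}$. We estimate $\iint Q(\partial^{\alpha'}F,\partial^{\alpha-\alpha'}F)\phi_\alpha$ in three cases.

* If $\alpha'=0$, (3.3) bounds it by $-\iint\omega A[F]\nabla\phi_\alpha\cdot\nabla\phi_\alpha+C\kappa Y$.
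* If $|\alpha'|=1$, use $Q(g,h)=\nabla\cdot(A[g]\nabla h)-B[g]\cdot\nabla h+8\pi gh$. The last two terms contribute $C\kappa Y$. Since $F\ge0$, Taylor's formula on unit balls gives $|\partial F|^2\le C\kappa\langle w\rangle^{-12}F$. Hence
$$|A[\partial F]\xi\cdot\xi'|\le C\kappa^{1/2}(A[F]\xi\cdot\xi)^{1/2}|\xi'| .$$
So the first term is absorbed by the dissipation from the case $\alpha'=0$, up to $C\kappa Y$.
* If $|\alpha'|\ge2$, use the nondivergence form and $|A[g]|\le C|g|_*$. Put the coefficient in $L_X^\infty$ if $|\alpha'|\le6$, and otherwise put the other factor in $L_X^\infty$. In $\partial^{\alpha'}F\,\partial^{\alpha-\alpha'}F$, one factor has order at most four and is bounded by $C\kappa$. These terms contribute $C\kappa Y$.

The transport commutators and the transport of $\omega$ contribute at most
$$
C_\Lambda t^{-2}\log^2t\,\sum\iint\langle w\rangle^2\omega\phi_\alpha^2 .
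$$
The time derivative of the weight contributes $-\frac q8t^{-3/2}\sum\iint|w|^2\omega\phi_\alpha^2$. With (5.5), for large $t_1$,
$$
\dot Y\le C(\kappa+t^{-3/2})Y+\epsilon^2\rho(X_0)^{2-2\theta}e^{-t}.
$$
If $t_0>t_1$, then $\kappa t_0=C_\Lambda t_0^{-1/5}\le1$. Gronwall's inequality and (5.4) at $t_1$ prove (5.6).

### Step 3: applying Proposition 4.1

Suppose $t_0<t_2$. Set
$$
\delta=\delta_0\rho(X_0)^{2\theta},\qquad Z=\frac{X-X_0}\delta,\qquad\tau=\rho_0(t-t_0),\qquad G=\frac F{\rho_0},\qquad r=1+\frac{t^{-1/4}}\delta ,
$$
and $\bar G_0(w)=e^{-q|w|^2}u(t_1,w,X_0)\in\mathcal G_K$.

Since $\rho(X_0)^{-1}\le\rho_0^{-1}\le t_0^{4/3}$, we have $\delta^{-1}\le t_0^{1/100}$ for large $t_1$. In particular $1\le r\le2$. Equation (5.1) takes the form in Proposition 4.1, with $D=\delta\nabla_{X,w}$ and $b=\rho_0^{-1}\delta^{-1}t^{-2}\mathsf b$. We verify the hypotheses, uniformly in $X_0$ and $\epsilon$.

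*(H1).* We have $1+\tau\le t$ and $(1+\tau)/\rho_0\le2t^{4/3}$. So $(1+\tau)^{3/2}$ times the norm of the coefficients is at most
$$
C_\Lambda\delta^{-5/2}t^{-1/6}\log^2t\le C_\Lambda t^{-1/8}.
$$

*(H3).* By (5.5) with $R=\delta$, the integral is at most $\delta^{-3}\rho(X_0)^{-2\theta}\int_{t_0}^\infty t^3e^{-t}dt$. This tends to zero as $t_1\to\infty$.

*(H2), derivatives.* By (5.6), the weighted norm of $D^\alpha G$ is at most $C\delta^{|\alpha|-3/2}\rho(X_0)^{-\theta}$. For $|\alpha|=1$, Sobolev's inequality in $X$ improves this to $C\delta\rho(X_0)^{-\theta}$. So for $1\le|\alpha|\le8$ these norms are at most $C\delta_0^{1/2}$.

*(H2), order zero.* Let $w_{\max}^2=4q^{-1}\log t_0$. By (5.6) and Sobolev's inequality in $X$, the region $|w|\ge w_{\max}$ contributes at most
$$
C\rho(X_0)^{-2\theta}e^{-qw_{\max}^2/8}\le Ct_0^{-2/5}.
$$

Now let $|w^0|\le w_{\max}$ and $|X^0-X_0|\le2\delta$. Let $(X(t),w(t))$, for $t_1\le t\le t_0$, be the characteristic of (5.1) ending at $(X^0,w^0)$. By (5.3), for large $t_1$,
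$$
|X(t)-X^0|+|w(t)-w^0|\le t_1^{-1/2}\langle w^0\rangle .
$$
Put $\tilde v=X+w/t$. Its derivative along the characteristic is $P/t^2+\dot w/t$. The spatial decay in (5.3) gives
$$
\langle\tilde v\rangle\,|d\tilde v/dt|\le C_\Lambda t^{-2}\log^2t\,\langle w^0\rangle^2 .
$$
So $\tilde v$ and $\log\rho(\tilde v)$ vary by at most $t_1^{-1/2}\langle w^0\rangle^2$.

At time $t_0$ we have $|\tilde v-X_0|\le3\delta$, so $|\log\rho(\tilde v)-\log\rho(X_0)|\le C\delta_0$ by (5.2). At time $t_1$ we have $(w,\tilde v)=(y,v)$. Thus (1.2) gives
$$
\big|\rho_0^{-1}F(t_1,X(t_1),w(t_1))-\bar G_0(w^0)\big|\le C(\delta_0+t_1^{-1/2})e^{-q|w^0|^2/2}.
$$

It remains to add the collision term along the characteristic, which is needed only if $t_0=\rho_0^{-3/4}>t_1$. By (B) and (5.2),
$$
|Q(F,F)|\le C_\Lambda\epsilon^2\rho(X(t))^{1.9}\le C_\Lambda\rho_0^{1.85}e^{C|w^0|^2/t_1}.
$$
Therefore
$$
\rho_0^{-1}\int_{t_1}^{t_0}|Q(F,F)|\,dt\le C_\Lambda t_0^{-2/15+C/t_1}\le t_0^{-1/10}.
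$$
Since $\beta_0\le q/400$, this error contributes at most $Cw_{\max}^3t_0^{0.03-0.2}$ to (H2).

Altogether, the left side of (H2) is at most $C\delta_0+o(1)$ as $t_1\to\infty$. Fix $\delta_0$ with $C\delta_0\le\zeta^2/2$. This choice does not depend on $\Lambda$. For large $t_1$, Proposition 4.1 applies and gives, for $t_0\le t\le t_2$,
$$
\|\langle w\rangle^{12}F(t)\|_{H^8(B_\delta(X_0)\times\mathbb R^3)}\le C\rho_0\,\delta^{-13/2}. \tag{5.7}
$$

### Step 4: closing the bootstrap

Fix $t\in[t_1,t_2]$ and $X_1$. If $t\le t_0(X_0)$ for some $X_0\in B_1(X_1)$, then (5.6) bounds the norm in (B) on $B_1(X_1)$ by $C\epsilon\rho(X_1)^{1-2\theta}$.

Otherwise (5.7) holds for every $X_0\in B_1(X_1)$. By (5.2), these points satisfy
$$
\rho_0\le C\epsilon\rho(X_1)^{1-\theta},\qquad\delta\ge\delta_1:=c\,\delta_0\rho(X_1)^{3\theta}.
$$
Cover $B_1(X_1)$ by $C\delta_1^{-3}$ balls of radius $\delta_1$ centred in it. The norm in (B) is then at most
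$$
C\epsilon\rho(X_1)^{1-\theta}\delta_1^{-8}\le C\delta_0^{-8}\epsilon\rho(X_1)^{0.975}.
$$
Choose $\Lambda=2C\delta_0^{-8}$, and then $t_1$ large. Then (B) holds with $\Lambda/2$. By continuity it holds on the whole interval of existence. By Step 1 and Lemma 2.1, that interval is $[t_1,\infty)$.

### Step 5: asymptotics

The decay of the density and the field follows from (B). Near each $X_0$, (4.2) and (4.3) show that $F$ converges in $L^2$ to a local Maxwellian $F_\infty$ with positive density and temperature. They also give
$$
\Big|\int(1,w,|w|^2)\Big(\frac{F_\infty(X_0,w)}{\epsilon\rho(X_0)}-e^{-q|w|^2}u(t_1,w,X_0)\Big)dw\Big|\le C\zeta. \tag{5.8}
$$
By (B), $|F|+|\nabla F|\le C_\Lambda\epsilon\langle X\rangle^{-6}\langle w\rangle^{-12}$. So $F\to F_\infty$ in $L^1\cap L^\infty(\mathbb R^6)$.

Integrating (5.1) in $w$ gives $\partial_tn=-t^{-2}\nabla_X\cdot\int(w+P)F\,dw$. Hence $\|\mathcal E-\mathcal E_\infty\|_\infty\le C_\Lambda\epsilon\,t^{-1}\log t$. It follows that $P-\mathcal E_\infty\log t$ converges uniformly to some $P_\infty$, with
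$$
\|P_\infty\|_\infty\le C_\Lambda\epsilon\log t_1. \tag{5.9}
$$
This proves (1.3) with $\mathcal M_\infty(X,w)=F_\infty(X,w-P_\infty(X))$. ∎

## 6. Proofs of Theorems 1 and 2

**Theorem 1.** Fix any $t_1$. For $\epsilon$ small depending on $K$ and $t_1$, Lemma 2.1 and (2.2) give a solution on $[0,t_1]$ with $\|f\|_{(8)}\le C_K\epsilon$. The coefficients of the equation for $e^{c\Phi}u$, and $c\Phi$ itself, are then $O_{K,t_1}(\epsilon)$ in $C^8$. Consequently, for small $\epsilon$,
$$
\|u(t_1)\|_{C^8}\le C_0K,\qquad\|u(t_1)-u(0)\|_\infty\le C_{K,t_1}\epsilon ,
$$
where $C_0\ge2$ does not depend on $t_1$. So $u(t_1)\in\mathcal A_{C_0K}$ for small $\epsilon$.

Choose $t_1$ from Theorem 3 for the class $\mathcal A_{C_0K}$, and then choose $\epsilon_0$. This gives global existence and thermalization. By (5.8) and (5.9), the upper limit as $\epsilon\to0$ of the quantity in (1.4) is at most $C\zeta$. The solution does not depend on $\zeta$, which is arbitrary. This proves (1.4). ∎

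**Theorem 2.** Take $p=0$ and $\epsilon=1$, so that $\mathcal M$ corresponds to the constant solution $u=m_0$. Fix $K$ such that $\mathcal A_K$ contains a $C^8$ neighbourhood of $m_0$ in $C_b^\infty$. Take $t_1$ from Theorem 3.

By Lemma 2.1(2), $u-m_0$ solves (2.1) with the source $m_0\mathsf C$. The coefficient $\mathsf C$ is linear in $f$ and vanishes for $f=\mathcal M$. So the source is bounded in $C^8$ by $C\|u-m_0\|_{C^8}$. For small $h_0$, (2.2) and a continuity argument give
$$
\sup_{[0,t_1]}\|u-m_0\|_{C^8}\le C_{t_1}\|h_0\|_{C^8}.
$$
Hence $u(t_1)\in\mathcal A_K$, and Theorem 3 applies.

By the maximum principle, $u$ has a positive lower bound on bounded time intervals. The function $\log\mathcal M$ is constant along free transport and is a collision invariant at each $(t,x)$. The H-theorem therefore gives
$$
\iint\Big(f\log\frac f{\mathcal M}-f+\mathcal M\Big)(t)\,dx\,dv\le\iint\mathcal M(0)\,h_0^2\,dx\,dv .
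$$
The Csiszár–Kullback–Pinsker inequality yields the $L^1$ bound.

Here $P=0$, so (B) and the estimate on $[0,t_1]$ bound $f$ in $C^4_{y,v}$ uniformly in time. The interpolation inequality $\|h\|_{C^2}\le C\|h\|_{L^1}^{1/5}\|h\|_{C^4}^{4/5}$ on $\mathbb R^6$ gives the second bound. ∎

## References

[BGGL] C. Bardos, I. Gamba, F. Golse, C. D. Levermore, *Global solutions of the Boltzmann equation over $\mathbb R^D$ near global Maxwellians with small mass*, Comm. Math. Phys. 346 (2016).

[Ca] R. Caflisch, *The fluid dynamic limit of the nonlinear Boltzmann equation*, Comm. Pure Appl. Math. 33 (1980).

[CDH] K. Carrapatoso, L. Desvillettes, L. He, *Estimates for the large time behavior of the Landau equation in the Coulomb case*, Arch. Ration. Mech. Anal. 224 (2017); arXiv:1510.08704.

[CDL] C. Cao, D. Deng, X. Li, *The Vlasov–Maxwell–Boltzmann/Landau system with polynomial perturbation near Maxwellian*, arXiv:2312.15510.

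[Ch] S. Chaturvedi, *Stability of vacuum for the Landau equation with hard potentials*, arXiv:2001.07208.

[CL] S. Chaturvedi, J. Luk, *Linear stability of traveling Maxwellians for Landau equation with very soft potentials*, arXiv:2608.18407.

[DYZ1] R. Duan, T. Yang, H. Zhao, *The Vlasov–Poisson–Boltzmann system for soft potentials*, Math. Models Methods Appl. Sci. 23 (2013).

[DYZ2] R. Duan, T. Yang, H. Zhao, *Global solutions to the Vlasov–Poisson–Landau system*, arXiv:1112.3261.

[G1] Y. Guo, *The Vlasov–Poisson–Boltzmann system near vacuum*, Comm. Math. Phys. 218 (2001).

[G2] Y. Guo, *The Landau equation in a periodic box*, Comm. Math. Phys. 231 (2002).

[G3] Y. Guo, *The Vlasov–Poisson–Landau system in a periodic box*, J. Amer. Math. Soc. 25 (2012).

[GS] N. Guillen, L. Silvestre, *The Landau equation does not blow up*, Acta Math. 234 (2025); arXiv:2311.09420.

[HL] L.-B. He, W.-W. Li, *Global stability and scattering theory for non-cutoff Boltzmann equation with soft potentials in the whole space: weak collision regime*, arXiv:2309.01496.

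[IPWW] A. Ionescu, B. Pausader, X. Wang, K. Widmayer, *On the asymptotic behavior of solutions to the Vlasov–Poisson system*, Int. Math. Res. Not. (2022).

[IR] R. Illner, G. Rein, *Time decay of the solutions of the Vlasov–Poisson system in the plasma physical case*, Math. Methods Appl. Sci. 19 (1996).

[Li] X. Li, *Leafwise thermalization near vacuum for the inhomogeneous Landau equation with very soft and Coulomb potentials*, arXiv:2611.18962.

[Lu] J. Luk, *Stability of vacuum for the Landau equation with moderately soft potentials*, Ann. PDE 5 (2019); arXiv:1807.07551.

[LYY] T.-P. Liu, T. Yang, S.-H. Yu, *Energy method for Boltzmann equation*, Physica D 188 (2004).

[O] O. A. Oleinik, *On the smoothness of solutions of degenerating elliptic and parabolic equations*, Dokl. Akad. Nauk SSSR 163 (1965).

[SV] D. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

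[SZ] R. Strain, K. Zhu, *The Vlasov–Poisson–Landau system in $\mathbb R^3_x$*, Arch. Ration. Mech. Anal. 210 (2013).

[XXZ] Q. Xiao, L. Xiong, H. Zhao, *The Vlasov–Poisson–Boltzmann system for the whole range of cutoff soft potentials*, J. Funct. Anal. 272 (2017). Lemma numbers refer to the 2014 arXiv version.
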